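\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\Eff}{\mathrm{Eff}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
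\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\C{{\mathbb{C}}}
\def\K{{\mathbb{K}}}
\def\LL{{\mathbb{L}}}
\def\T{{\mathbb{T}}}

\title{Normal images of toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a normal complex projective variety is the image of a complete toric variety if and only if it is the quotient of a projective toric variety by a finite group. In that case its universal quasi-\'etale cover is toric. There is no restriction on the dimension, the Picard number or the singularities. We deduce this from the analogous statement for graded subrings of normal semigroup rings.
\end{abstract}

\maketitle

\section{Introduction}

Few varieties are images of projective space. Answering a question of Remmert and Van de Ven, Lazarsfeld proves in \cite{Laz84} that the only smooth image of $\mathbb{P}^n$ of positive dimension is $\mathbb{P}^n$. In \cite{OW}, Occhetta and Wi\'sniewski show that a smooth image of Picard number 1 of a complete toric variety is a projective space, and they conjecture that every smooth image of a complete toric variety is toric. Achinger, Witaszek and Zdanowicz relate this conjecture to liftings of Frobenius and prove it for surfaces and Fano threefolds in \cite{AWZ1,AWZ2}. Kawakami and Totaro show in \cite{KT} that images of toric varieties satisfy Bott vanishing.

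When the image is allowed to be singular, all quotients by finite groups appear, and the question is whether anything else does. For log del Pezzo images of $\mathbb{P}^2$, Gurjar, Pradeep and Zhang conjecture in \cite{GPZ} that one only obtains finite quotients of weighted projective planes. This was recently proved, for $\mathbb{P}^n$ in every dimension, by Liu \cite[Cor.~1.8]{Liu}. He derives it from the fact that a normal finite image of a smooth variety has quotient singularities, which was obtained independently by Z.~Xu (cf.~\cite[\S1.6]{Liu}). The deduction uses that the affine cone over $\mathbb{P}^n$ is smooth. The cone over a projective toric variety of Picard number at least 2 is not even $\Q$-factorial, so it is not covered by these results.\\

In this article we determine the normal projective images of all complete toric varieties. We work over $\C$, and a finite cover of normal varieties is called \emph{quasi-\'etale} if it is \'etale in codimension one.

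\begin{theorem}\label{main}
Let $X$ be a normal projective variety. The following are equivalent:
\begin{itemize}
\item[(1)] There is a surjective morphism from a complete toric variety to $X$.
\item[(2)] $X$ is the quotient of a projective toric variety by a finite group.
\item[(3)] The group $\pi_1(X_\reg)$ is finite and the universal quasi-\'etale cover of $X$ is toric.
\end{itemize}
\end{theorem}

The group in (2) need not normalize the torus. Since smooth projective unirational varieties are simply connected, the following consequence contains the conjecture of Occhetta and Wi\'sniewski for projective varieties.

\begin{corollary}
A normal projective image $X$ of a complete toric variety is toric as soon as $X_\reg$ is simply connected. In particular, this holds if $X$ is smooth.
\end{corollary}

Theorem \ref{main} follows from a statement about graded rings.

\begin{theorem}\label{affine}
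Let $S$ be a normal affine semigroup ring, with a positive grading for which the monomials are homogeneous. Let $R\subset S$ be a normal graded subalgebra over which $S$ is finite, and put $C=\Spec R$. Then $\pi_1(C_\reg)$ is finite and the universal quasi-\'etale cover of $C$ is toric. In particular, if $R$ is factorial and $C_\reg$ is simply connected, then $R$ is a polynomial ring.
\end{theorem}

Both the grading and the characteristic are used in the proof. We make no claim about ungraded germs or about positive characteristic.

After passing to a Cox ring, we may assume that $R$ is factorial and $C_\reg$ is simply connected. As in \cite{HM,OW}, we then exploit the invariant vector fields on the source. We show that they descend to $C$ modulo vector fields of negative degree. This rests on the observation behind Chevalley's theorem \cite{Che}, namely that $x-gx$ vanishes along the mirror of a pseudoreflection $g$. We apply it to the Galois group of an absolute integral closure of $R$, a setting which is also used in \cite{Liu}. If no prime element of $R$ is a monomial in $S$, it follows that a unipotent group acts transitively on $C$. The remaining cases are handled by splitting off a variable or by a degeneration.\\

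The article is organized in three further sections. Section \ref{sec cones} reduces Theorem \ref{main} to Theorem \ref{affine} and studies the prime elements of $R$ that are monomials. Section \ref{sec descent} contains the descent argument, which is the main step. Section \ref{sec proof} proves Theorem \ref{affine} by examining a minimal counterexample.

\section{Cones with a toric cover}\label{sec cones}

\subsection{Generalities}
A \emph{cone} is a normal affine variety $C=\Spec R$ with a non-negative grading of $R$ such that $R_0=\C$. We allow rational degrees, and we write $d=\dim C$. A \emph{toric cover} of $C$ is a finite surjective morphism
\[f:\Spec S\to C,\qquad S=\C[\sigma^\vee\cap M],\]
such that the grading of $R$ is induced by a rational vector $\xi$ in the interior of $\sigma$. Here $M$ and $N$ are dual lattices and $\sigma\subset N_{\mathbb R}$ is strictly convex of dimension $d$. We denote monomials by $\chi^m$, and the primitive generators of the rays of $\sigma$ by $v_1,\ldots,v_\rho$.

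A prime divisor of $C$ is called \emph{monomial} if all the components of its preimage are toric divisors. Let $\Gamma$ be the sum of the monomial divisors. By abuse of language, we say that $C$ is \emph{simply connected} if $C_\reg$ is.

\begin{lemma}\label{lem covers}
Let $C$ be a cone with a toric cover of degree $\delta$.
\begin{itemize}
\item[1.] Let $C'\to C$ be a finite cover, with $C'$ normal, that is \'etale over $C_\reg\smallsetminus\Gamma$. Then $C'$ is a cone, and each component of the normalized fiber product with $\Spec S$ is a toric cover of $C'$. It has degree at most $\delta$ and is defined by the same cone $\sigma$.
\item[2.] The group $\pi_1(C_\reg)$ is finite and $\Cl(C)$ has rank at most $\rho$.
\item[3.] If $C$ is simply connected, then $\Cl(C)$ is free of finite rank. The spectrum of the Cox ring of $C$ is then a factorial, simply connected cone with a toric cover of degree $\delta$.
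\end{itemize}
\end{lemma}

\begin{proof}
In 1, the $\mathbb{G}_m$-action lifts to $C'$ after an isogeny. A dominant component of the normalized fiber product is \'etale over the torus by purity, so it is obtained by enlarging $M$.

For 2, the smooth points of $f^{-1}(C_\reg)$ form an open set whose complement has codimension at least 2. Its fundamental group $N/\langle v_1,\ldots,v_\rho\rangle$ is finite and has image of finite index in $\pi_1(C_\reg)$. Moreover, the kernel of $f^*:\Cl(R)\to\Cl(S)$ is killed by $\delta$.

For 3, a non-trivial torsion class would give a quasi-\'etale cover. Hence $\Cl(R)$ is torsion-free and embeds in $\Cl(S)$. Represent a basis by $\mathbb{G}_m$-invariant divisors, which generate a group $\mathcal D$, and consider
\[\widehat R=\bigoplus_{D\in\mathcal D}R(D)\ \subset\ \widehat S=\bigoplus_{D\in\mathcal D}S(f^*D).\]
Every $f^*D$ differs from a toric divisor by the divisor of a homogeneous function. So $\widehat S$ is a normal affine semigroup ring, whose monomials are homogeneous for the grading by $\Q\oplus\mathcal D$. It is the integral closure of $\widehat R$ in an extension of degree $\delta$, and thus $\widehat R$ is finitely generated. The units of $\widehat S$ are constant because $f^*$ is injective, and so are its elements of degree $(0,0)$. Hence some linear form on $\Q\oplus\mathcal D$ is positive on the degrees of all non-constant monomials. This gives the toric cover.

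The ring $\widehat R$ is factorial, and outside codimension 2 its spectrum is a torsor over $C_\reg$ under a torus \cite[\S\S1.5--1.6]{ADHL}. The fundamental group of this torsor is abelian, and it is finite by 2. It is therefore trivial by factoriality.
\end{proof}

We call $C$ \emph{virtually toric} if its universal quasi-\'etale cover $\widetilde C$ is toric. This property does not depend on the grading. It holds if and only if the Cox ring of $\widetilde C$ is a polynomial ring. Indeed, one implication is \cite{Cox}. For the other, the variables can be taken to be homogeneous for the grading by $\Q\oplus\mathcal D$. This also shows that the toric structure of $\widetilde C$ can be chosen so that the given grading comes from the torus.

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{affine}]
The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are clear. Let $g:Y\to X$ be as in (1) and let $L$ be an ample line bundle on $X$. The section ring $S$ of $g^*L$ is the semigroup ring of the cone over a lattice polytope, and it is finite over the section ring $R$ of $L$. So $C=\Spec R$ is virtually toric. Since $C\smallsetminus\{0\}\to X$ is a $\mathbb{G}_m$-torsor, $\pi_1(X_\reg)$ is the quotient of $\pi_1(C_\reg)$ by the class of a fiber (we may assume $\dim X>0$). The universal quasi-\'etale cover of $X$ is then $\Proj\cO(\widetilde C)$, which is toric.
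\end{proof}

\subsection{Monomial divisors}
For the rest of this section $R$ is factorial, and we fix a toric cover of degree $\delta$. The monomial divisors $\Gamma_1,\ldots,\Gamma_k$ are cut out by prime elements $r_1,\ldots,r_k\in R$ that are monomials in $S$. These are multiplicatively independent, hence algebraically independent, so $k\leq d$. A factor in $S$ of a monomial is a scalar multiple of a monomial. Hence every monomial that belongs to $R$ is a product of the $r_i$.

Let $\vol$ be a generator of the canonical module of $R$, and put
\[\Theta=\vol/(r_1\cdots r_k).\]
For a rational top form $\eta$ and a prime divisor $E$ over a variety, put $a(E,\eta)=1+\ord_E\eta$. Under a finite extension this number is multiplied by the ramification index. We use the terminology of \cite{KM} for singularities of pairs.

\begin{lemma}\label{lem lc}
The following hold:
\begin{itemize}
\item[1.] If a $p$-form on $C$ has in codimension one at worst logarithmic poles along $\Gamma$, then its pullback lies in $S\otimes\bigwedge^pM$, where $m\in M$ stands for $\dlog\chi^m$.
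\item[2.] The pair $(C,\Gamma)$ is log canonical and $C$ is klt.
\item[3.] Every extension to $\Frac S$ of a log canonical place of $(C,\Gamma)$ is a toric valuation.
\end{itemize}
\end{lemma}

\begin{proof}
In 1, the pullback has in codimension one at worst logarithmic poles along the toric boundary, and such forms make up $S\otimes\bigwedge^pM$. In particular $f^*\Theta=J\omega$, where $J\in S$ and $\omega$ is the invariant top form. For a divisor $E$ over $\Spec S$ we have $a(E,\omega)\geq0$, with equality only if $E$ is toric. This proves 3 and shows that $(C,\Gamma)$ is log canonical. Finally, $f^*\vol/\omega$ vanishes on the whole toric boundary, so $a(E,f^*\vol)>0$ for every $E$.
\end{proof}

Let $r$ be one of the $r_i$ and let $\fp\subset S$ be a height one prime containing $r$. Then $S/\fp$ is the semigroup ring of a facet of $\sigma^\vee$, and it is finite of degree at most $\delta$ over $R/(r)$.

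\begin{lemma}\label{lem split}
Assume that $R/(r)$ is regular in codimension one. Then $R$ is a polynomial ring $R'[r]$ over a graded subring $R'\cong R/(r)$.
\end{lemma}

\begin{proof}
The residue $\beta$ of $\vol/r$ is a nowhere vanishing top form on the smooth locus of $\{r=0\}$. Let $D=\Spec S/\fp$, and let $v$ be the corresponding ray. By hypothesis, the pullback of $\beta$ to $D$ is regular in codimension one. It is therefore equal to $\sum_m c_m\chi^m\otimes\epsilon$, where $\epsilon$ generates $\bigwedge^{d-1}(M\cap v^\perp)$ and $m$ runs over the relative interior of $\sigma^\vee\cap v^\perp$.

The same expression defines a $(d-1)$-form $\eta$ on $\Spec S$. We have $\langle m,v_i\rangle>0$ for $v_i\neq v$. So $\eta$ is regular in codimension one and restricts to zero on every toric divisor other than $D$. The form $\Tr\eta$ on $C$ is regular in codimension one. Its restriction to $\{r=0\}$ is the sum of the traces of the restrictions of $\eta$ to the divisors above, weighted by the ramification indices. It is thus equal to $c\beta$ for a positive integer $c$.

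Define a derivation $\partial$ of $R$ by $dg\wedge\Tr\eta=c\,\partial(g)\vol$. Taking the residue of $\dlog r\wedge\Tr\eta$ gives $\partial r\equiv1\pmod r$. After replacing $\partial$ by a homogeneous component we have $\partial r=1$. Then $\partial$ has negative degree, so it is locally nilpotent, and Taylor's formula gives $R=(\ker\partial)[r]$.
\end{proof}

\subsection{Changing the cover}
When a monomial divisor is singular in codimension one, we apply Lemma \ref{lem split} to the Rees algebra of a plt blow-up instead. Degenerations of this kind are familiar from \cite{LX}. Here the degeneration turns out to be trivial, and it provides a new toric cover that respects a second grading.

\begin{proposition}\label{prop degen}
Assume that $\Gamma_1$ is singular in codimension one. Then there is a cone $C'=\Spec R'$, isomorphic to $C$ as a variety, with a toric cover $S'=\C[\sigma'^\vee\cap M']$ of degree at most $\delta$. Moreover, there are non-constant monomials $\bar r_1,\ldots,\bar r_k\in R'$ and a rational vector $\zeta\in\sigma'$ such that:
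\begin{itemize}
\item[1.] $R'$ is graded by $\zeta$, and its subring of $\zeta$-weight $0$ has dimension at most $d-2$;
\item[2.] the product $\bar r_1\cdots\bar r_k$ is square-free;
\item[3.] $\bar r_2,\ldots,\bar r_k$ and $\vol_{C'}/(\bar r_1\cdots\bar r_k)$ have $\zeta$-weight $0$.
\end{itemize}
\end{proposition}

\begin{proof}
The pair $(C,\Gamma_1)$ is log canonical but not plt. So there is a projective birational morphism $C^\sharp\to C$ whose exceptional divisor $E$ is a log canonical place of $(C,\Gamma_1)$, with $-E$ relatively ample and $(C^\sharp,E)$ plt. We recall the construction from \cite[\S3.1]{Pro}. Take a $\Q$-factorial dlt modification $Z\to C$ of $(C,\Gamma_1)$ \cite[Thm.~3.1]{KK}. It has at least one exceptional divisor $E_i$, and $K_Z+\sum E_i\equiv_C\sum a_iE_i$ with $a_i>0$. Run the minimal model program over $C$ for the klt pair $(Z,\sum(1-\varepsilon a_i)E_i)$ \cite{BCHM}. It is also a program for $(Z,\sum E_i)$. It contracts every $E_i$, and it ends with $C$ because $C$ is factorial. Its last step is the required morphism.

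Put $w=\ord_E$. Since $(C,\Gamma)$ is log canonical, we have $a(E,\Theta)=0$ and $w(r_i)=0$ for $i\geq2$. By Lemma \ref{lem lc}, the extensions $w_1,\ldots,w_q$ of $w$ to $\Frac S$ are toric. Let $\fa_n=\{g\in R\mid w(g)\geq n\}$ and
\[\cR=\bigoplus_{n\in\Z}\fa_ns^{-n}.\]
The integral closure $\cS$ of $\cR$ in $(\Frac S)(s)$ is spanned by the $\chi^ms^{-n}$ with $\chi^m\in S$ and $n\leq w_j(\chi^m)$ for all $j$. Give this monomial the degree $b\langle m,\xi\rangle-n$, with $b\gg0$. Then $\Spec\cS$ is a toric cover of degree $\delta$ of the cone $\Spec\cR$. The elements $s$ and $\tilde r_i=r_is^{-w(r_i)}$ of $\cR$ are prime and are monomials. Since $\cR[s^{-1}]=R[s^{\pm1}]$, the ring $\cR$ is factorial.

We claim that $R'=\cR/(s)=\bigoplus\fa_n/\fa_{n+1}$ is regular in codimension one. It has dimension $d$, and the locus where all its elements with $n>0$ vanish is $\Spec R/\fa_1$, which has dimension at most $d-2$. The rest of $\Spec R'$ is the reduced preimage of $E$ in $\Spec_{C^\sharp}\bigoplus_{n\in\Z}\cO(-nE)$. \'Etale locally, this space is the product of $\mathbb{G}_m$ and an index one cover of $C^\sharp$ with respect to $E$. The preimage of $E$ is thus normal by \cite[Props.~5.20 and 5.51]{KM}, which proves the claim.

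Lemma \ref{lem split} gives $\cR\cong R'[s]$, and hence $R'\cong\cR/(s-1)=R$. Let $S'$ be the quotient of $\cS$ by a height one prime containing $s$. Let $\zeta$ be the grading by $n$, keep the grading $\xi$, and let $\bar r_i$ be the image of $\tilde r_i$. Then 1 holds.

Since $a(E,\Theta)=0$, the form $\Theta\wedge\dlog s$ has a simple pole along $\{s=0\}$. Up to a scalar it is therefore $\vol_{\cR}/(s\tilde r_1\cdots\tilde r_k)$, and its residue is $\vol_{C'}/(\bar r_1\cdots\bar r_k)$. It is invariant under rescaling $s$, which gives 3. By Lemma \ref{lem lc}, the pullback of the residue to $\Spec S'$ has at worst logarithmic poles. So the residue has at worst simple poles, which gives 2.
\end{proof}

\section{Descent of vector fields}\label{sec descent}

In this section $C=\Spec R$ is a factorial cone of dimension $d\geq2$ with a fixed toric cover. Outside a subset of codimension 2, the torus of $\Spec S$ maps to $C_\reg\smallsetminus\Gamma$. We will be interested in the following condition:
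\begin{equation}\label{star}
\text{the induced map }N\to\pi_1(C_\reg\smallsetminus\Gamma)\text{ is surjective.}\tag{$\star$}
\end{equation}

\subsection{Linear forms on covers of the Cox ring}
Let $P=\C[x_1,\ldots,x_\rho]\supset S$, where $\chi^m=\prod x_i^{\langle m,v_i\rangle}$. We grade $P$ by
\[\Lambda=\Q^\rho/(M_\Q\cap\xi^\perp).\]
The degrees of the $x_i$ are non-zero and span a strictly convex cone $\Eff\subset\Lambda$. We have $\deg\chi^m=\langle m,\xi\rangle H$ for a class $H$ in the interior of $\Eff$. If a non-zero linear form $\alpha$ is non-negative on $\Eff$, then it is positive on at least two variables. Indeed, otherwise a single variable would divide all non-constant monomials of $S$, which is impossible for $d\geq2$.

Let $T$ be a normal $\Lambda$-graded domain that is a finite extension of $P$. Let $\fp\subset T$ be a homogeneous prime of height one, with divisor $\Delta$. Write $\fp\cap P=(\ell)$ and $[\fp]=\deg\ell$. We define two graded modules of rational top forms on $\Spec T$:
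\begin{itemize}
\item $\Omega$ consists of the forms $\eta$ with $a(E,\eta)>0$ for every prime divisor $E$ over $\Spec T$;
\item $\Omega(\fp)\supset\Omega$ is defined in the same way, except that $a(\Delta,\eta)=0$ is allowed.
\end{itemize}
We identify $\eta=c\,dx_1\wedge\cdots\wedge dx_\rho$ with the linear form $b\mapsto\Tr(cb)$, and we give it the degree of $c$. Then
\[\Omega\subset\Hom_P(T,P),\qquad\Omega(\fp)\subset\Hom_P(\fp,P).\]
Both modules span the dual of $\Frac T$ over $\Frac P$, since $\Omega$ is the module of regular top forms on a resolution.

The next lemma is a multigraded relative of Lazarsfeld's positivity theorem for branched covers of projective space \cite{Laz80}. Its proof uses the Koszul complex as in Skoda's theorem, cf.~\cite[\S9.6]{Laz04}.

\begin{lemma}\label{key}
Let $-\lambda$ be the degree of a minimal homogeneous generator of the $P$-module $\Omega$ or $\Omega(\fp)$. Then $\lambda\in\Eff$. In the case of $\Omega(\fp)$, every face of $\Eff$ that contains $\lambda$ also contains $[\fp]$.
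\end{lemma}

\begin{proof}
We treat $\Omega(\fp)$; for $\Omega$ one omits $\Delta$. Let $\alpha\neq0$ be a rational linear form that is non-negative on $\Eff$. We must prove that $\alpha(\lambda)\geq0$, with strict inequality if $\alpha([\fp])>0$.

Grade $T=\bigoplus_{n\geq0}T_n$ by $\alpha$, scaled so that the degrees generate $\Z$. Let $\alpha_i$ be the degree of $x_i$, let $I=\{i\mid\alpha_i>0\}$, and put $e=|I|\geq2$ and $A=\sum\alpha_i$. The morphism $\Proj T\to\Spec T_0$ has relative dimension $e-1$. Since $e\geq2$, the prime $\fp$ defines a divisor on $\Proj T$. By Demazure's construction \cite{Dem}, we have $T_n=H^0(\lfloor nD\rfloor)\tau^n$ for an ample $\Q$-divisor $D$ on $\Proj T$. Let $Z$ be a log resolution of $D$ and of the divisor of $\fp$. We write $D$ again for the pullback of the former, and $\Delta'$ for the strict transform of the latter. For $n\in\Z$ put
\[\cF_n=\omega_Z(\lceil nD+\varepsilon\Delta'\rceil),\qquad0<\varepsilon\ll1.\]

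A top form of weight $n$ can be written as $\eta=\tau^n\beta\wedge\dlog\tau$, with $\beta$ a rational top form on $Z$. We claim that a non-zero such $\eta$ lies in $\Omega(\fp)$ if and only if $n>0$ and $\beta\in H^0(\cF_n)$. Indeed, $\Spec_Z\bigoplus_{n\geq0}\cO(\lfloor nD\rfloor)$ is proper and birational over $\Spec T$. It is toroidal and simplicial, so it forms a plt pair with $\Delta$. It therefore suffices to test $\eta$ on the invariant divisors of this space. On the zero section we have $a=n$. Above a divisor $F\subset Z$ whose coefficient in $D$ is $p/q$ in lowest terms, we have $a=np+q(1+\ord_F\beta)$. The claim follows.

Now $\bigoplus_{n\in\Z}\cF_n$ is a module over $\bigoplus_{n\in\Z}\cO(\lfloor nD\rfloor)$, and locally on $Z$ some $x_i$ with $i\in I$ is a unit of this algebra. So the Koszul complex
\[0\to\cF_{n-A}\to\cdots\to\bigoplus_{i\in I}\cF_{n-\alpha_i}\to\cF_n\to0\]
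is exact. The divisor $D$ is nef and big over $\Spec T_0$, and so is its restriction to $\Delta'$. Kawamata--Viehweg vanishing on $Z$ and on $\Delta'$ shows that $\cF_j$ has no higher cohomology for $j>0$. Hence the cokernel of
\[\bigoplus_{i\in I}H^0(\cF_{n-\alpha_i})\to H^0(\cF_n)\]
vanishes for $n>A$, and it is $H^{e-1}(Z,\omega_Z(\Delta'))$ for $n=A$. A form of degree $-\lambda$ has weight $n=A-\alpha(\lambda)$. Thus $\alpha(\lambda)\geq0$ for a minimal generator.

Assume that $\alpha([\fp])>0$. Then $\Delta'$ dominates $\Spec T_0$, so $H^{e-1}(Z,\omega_Z(\Delta'))$ is a torsion-free $T_0$-module by \cite[Thm.~6.3(i)]{Fuj}. It vanishes at the generic point by Serre duality. It is therefore zero, and $\alpha(\lambda)>0$.
\end{proof}

\subsection{Sections of lowest degree}
We need a ring that contains all graded finite extensions. Choose compatible roots $x^a$, for $a\in\Q^\rho$, in an algebraic closure of $\Frac P$. Let $K$ be the algebraic closure of the field generated by the $x^a$ of degree 0. It is an algebraic closure of the function field of $\Proj S$. Put
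\[\LL=\sum_aKx^a,\qquad\K=\bigoplus_{t\in\Q}\LL_{tH}.\]
The ring $\LL$ is $\Lambda$-graded and its non-zero homogeneous elements are invertible. Let $\widehat B$ be the integral closure of $P$ in $\LL$. Then $B=\widehat B\cap\K$ is the integral closure of $R$ in $\K$. Let $\cG$ be the Galois group of $B$ over $R$. It acts on $\K$ and preserves degrees.

By a \emph{prime} we mean a valuation $\nu$ of $K$ that lies over a prime divisor of $\Proj S$. Primes correspond to homogeneous height one prime ideals $\mathfrak P_\nu$ of $\widehat B$, and by intersection to those of $B$. We write $\mathfrak P_\nu\cap P=(\ell_\nu)$ and $[\nu]=\deg\ell_\nu$, and we call $\nu$ \emph{toric} if $\ell_\nu$ is a variable. The group $\cG$ permutes the primes. If $g$ lies in the inertia group of $\nu$, then $(1-g)B\subset\mathfrak P_\nu$.

Let $\cN$ be the closed normal subgroup of $\cG$ generated by the inertia groups of the non-toric primes. Every prime that does not lie over $\Gamma$ has a non-toric conjugate. So $\cG/\cN$ is the profinite completion of $\pi_1(C_\reg\smallsetminus\Gamma)$. Under \eqref{star} this quotient is abelian, and $\cG$ is generated by $\cN$ and the subgroup that fixes $S$.

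\begin{proposition}\label{prop descent}
Assume \eqref{star}. Let $\mathcal M$ be a finitely generated graded $R$-module, and write $\cH(-)=\Hom_R(\mathcal M,-)$. Then, for every $t\in\Q$,
\[\cH(B)_t\subset\cH(R)_t+\LL\cdot\cH(R)_{<t}.\]
\end{proposition}

\begin{proof}
Let $F_t$ be the $\LL$-span of $\cH(B)_t$. It increases with $t$, and we put $F_{<t}=\bigcup_{t'<t}F_{t'}$. Let $s_1,\ldots,s_q$ be homogeneous generators of the $P$-module $\cH(P)$, and put $D_j=tH-\deg s_j$.

We first show that $F_t$ is spanned by the $s_j$ with $D_j\in\Eff$. If $D_j=\deg x^a$ with $a\geq0$, then $x^as_j\in\cH(B)_t$. Conversely, an element $y\in\cH(B)_t$ takes its values in some ring $T\subset\widehat B$ as in Lemma \ref{key}. It lies in the $\LL$-span of the $\varphi\circ y\in\cH(P)$, where $\varphi$ runs over minimal generators of $\Omega$. If $\varphi$ has degree $-\lambda$, then
\begin{equation}\label{eq expand}
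\varphi\circ y=\sum_jp_js_j,\qquad p_j\in P,\qquad D_j=\lambda+\deg p_j\ \text{ whenever }p_j\neq0,
\end{equation}
and $\lambda\in\Eff$. This proves the assertion.

It follows that $F_t=0$ for $t\ll0$, and that the filtration has finitely many jumps, each attained at a rational number. By induction on the jumps, it is enough to prove that $\cH(B)_t\subset\cH(R)_t+F_{<t}$.

Fix $t$. The subspace $\cH(B)_t\cap F_{<t}$ is stable under $\cG$, since it does not change if we take spans over $\K$ instead of $\LL$. Call $j$ \emph{relevant} if $D_j\in\Eff$ and $s_j\notin F_{<t}$. From now on, the indices $i$ and $j$ are relevant. Let $\Phi_j$ be the smallest face of $\Eff$ that contains $D_j$. It is a proper face, since otherwise $s_j\in F_{<t}$. Let $M_j\subset\Q^\rho$ be the space of all $b$ such that $x^b$ has degree 0 and only involves variables with degree in $\Phi_j$. Let $L_j\subset K$ be the algebraic closure of $\C(x^b\mid b\in M_j)$.

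A homogeneous polynomial has its degree in $\Phi_j$ if and only if all its variables do. Hence, for a non-toric prime $\nu$,
\begin{equation}\label{eq vertical}
[\nu]\in\Phi_j\iff\nu\text{ is non-trivial on }L_j.
\end{equation}
We will also use the following remark. Let $z\in K\smallsetminus L_j$. Then, for all but finitely many $c\in\C$, every prime with $\nu(z-c)>0$ is trivial on $L_j$. Indeed, $z$ and a transcendence basis of $L_j$ define a dominant rational map from a finite cover of $\Proj S$ to an affine space. Only finitely many divisors are polar for this map or have image of codimension at least 2.

Our aim is to prove that every $L_j$ is equal to $\C$.

\medskip
\noindent\emph{Step 1. The set $\Sigma$ of primes $\nu$ with $[\nu]\in\bigcup_j\Phi_j$ is stable under $\cG$.}

We show that $\nu\in\Sigma$ if and only if some $y\in\cH(B)_t\smallsetminus F_{<t}$ takes its values in $\mathfrak P_\nu$. If $[\nu]\in\Phi_j$, then $D_j-\varepsilon[\nu]\in\Eff$ for a small rational $\varepsilon>0$, and we can take $y=\ell_\nu^\varepsilon x^as_j$. Conversely, let $y$ take its values in $\fp=\mathfrak P_\nu\cap T$. Some minimal generator $\varphi$ of $\Omega(\fp)$ satisfies $\varphi\circ y\notin F_{<t}$. Expanding as in \eqref{eq expand}, we find a relevant $j$ with $\lambda\in\Phi_j$. Then $[\nu]\in\Phi_j$ by Lemma \ref{key}.

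\medskip
\noindent\emph{Step 2. The group $\cG$ permutes the maximal fields among the $L_j$.}

It suffices to show that, for $g\in\cG$, the field $gL_j$ is contained in some $L_i$. Suppose not. Then each $\{b\in M_j\mid g(x^b)\in L_i\}$ is a proper subspace of $M_j$. So there is a Laurent monomial $z\in L_j$ such that $gz$ lies in no $L_i$. Let $c$ be general and let $\nu$ be a prime with $\nu(z-c)>0$. Then $\nu\in\Sigma$ by \eqref{eq vertical}. On the other hand, $g\nu$ is non-toric and trivial on every $L_i$. This contradicts Step 1.

\medskip
\noindent\emph{Step 3. Every maximal field $L=L_j$ is stable under $\cG$.}

The subgroup that fixes $S$ multiplies the $x^b$ of degree 0 by roots of unity, so it preserves all the $L_i$. By \eqref{star} and Step 2, it suffices to prove that $gL=L$ when $g$ lies in the inertia group of a non-toric prime $\nu$. Assume that $gL\neq L$; in particular $L\neq\C$.

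We first prove that $\nu$ is non-trivial on $L$. Choose a Laurent monomial $z\in L$ that lies in none of the fields $L_i\neq L$. In particular $z\notin gL$. Choose $x^a$ of degree $D_j$ in which all the variables of $\Phi_j$ have positive exponent and no others occur. Fix $n\geq2$ large enough that $ux^a\in\widehat B$, where $u=(z-c)^{1/n}$, and then take $c$ general. Put
\[y=ux^as_j\in\cH(B)_t.\]

Let $\nu'$ be a prime with $\nu'(z-c)>0$. It is non-toric, and it is trivial on every $L_i\neq L$. Let $K_1$ be the field generated over $\Frac P$ by $x^a$, $gz$ and the values of $g(x^as_j)$. It does not depend on $c$, so $\nu'$ is unramified in $K_1$. Since $gz-c$ is a unit at $\nu'$, the same is true in $K_2=K_1(gu)$. Thus $K_2(u)/K_2$ is cyclic of degree $n$ and totally ramified at $\nu'$. Let $T$ be the integral closure of $P$ in $K_2(u)$, and put $\fp=\mathfrak P_\nu\cap T$ and $\fq=\mathfrak P_{\nu'}\cap T$.

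The Galois group $\mu_n$ of $K_2(u)/K_2$ acts on $\Omega(\fq)$. Let $\Omega'$ be the direct summand on which it acts by the inverse of the character of $u$. The elements of $\Omega'$ vanish on $K_2$, and the other summands vanish on $ux^a$. Since $\mu_n$ acts trivially on $T/\fq$, the elements of $\Omega'$ have no residue along $\fq$, so $\Omega'\subset\Omega\subset\Omega(\fp)$. Choose a minimal generator $\varphi$ of $\Omega'$ with $\varphi(ux^a)\neq0$, and let $-\lambda$ be its degree. Then $y-gy$ takes its values in $\fp$, and
\[\varphi\circ(y-gy)=\varphi(ux^a)s_j\notin F_{<t}.\]

Write $\varphi$ in terms of minimal generators of $\Omega(\fp)$. One of the generators that occur, say $\varphi'$, satisfies $\varphi'\circ(y-gy)\notin F_{<t}$. Its degree $-\lambda'$ satisfies $\lambda'-\lambda\in\Eff$. As in \eqref{eq expand}, there is a relevant $i$ with $D_i-\lambda'\in\Eff$. So the face $\Phi_i$ contains both $\lambda$ and $\lambda'$. By Lemma \ref{key}, it contains both $[\nu']$ and $[\nu]$. The first of these facts forces $L_i=L$. The second then shows that $\nu$ is non-trivial on $L$.

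The residue field of $\nu$ on $L$ thus has transcendence degree at most $\dim M_j-1$. Write $gL=L_{j'}$. Since $g$ acts trivially on the residue field of $\nu$, the fields $L$ and $gL$ have the same residue field. It therefore contains the residues of the $x^b$ with $b\in M_j+M_{j'}$. But $\nu$ lies over a hypersurface of the torus, so these residues generate a field of transcendence degree at least $\dim(M_j+M_{j'})-1$. Hence $M_{j'}\subset M_j$ and $gL=L$, a contradiction.

\medskip
\noindent\emph{Step 4. Every $L_j$ is equal to $\C$.}

Suppose that a maximal field $L_j$ is different from $\C$. By Step 3, it contains a non-constant $\cG$-invariant element, obtained as a symmetric function of conjugates. Write it as $r'/r''$, where $r',r''\in R$ are coprime and homogeneous of the same positive degree. They remain coprime in $P$, since every homogeneous height one prime of $P$ contracts to a height one prime of $R$. As $r'/r''\in L_j$, both only involve variables with degree in $\Phi_j$. So $H\in\Phi_j$, which is impossible because $\Phi_j$ is a proper face.

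\medskip
\noindent\emph{Step 5. Conclusion.}

By Step 4 and \eqref{eq vertical}, every prime in $\Sigma$ is toric. Let $g$ lie in the inertia group of a non-toric prime $\nu$, and let $y\in\cH(B)_t$. Then $y-gy$ takes its values in $\mathfrak P_\nu$, so $y-gy\in F_{<t}$ by the proof of Step 1. Hence $\cG$ acts on $\cH(B)_t/(\cH(B)_t\cap F_{<t})$ through the abelian group $\cG/\cN$. This quotient is therefore spanned by images of elements $y$ on which $\cG$ acts by a character $\psi$.

The $\psi$-eigenspace of $B$ is a reflexive $R$-module of rank one, so it is free. If $\psi\neq1$, its generator has positive degree, and dividing by it shows that $y\in F_{<t}$. If $\psi=1$, then $y\in\cH(R)_t$.
\end{proof}

\subsection{Vector fields of negative degree}
We call a derivation $\partial$ of $R$ \emph{logarithmic} if $\partial r_i\in r_iR$ for all $i$. Let $\fu$ be the span of the logarithmic derivations of negative degree. It is finite-dimensional and kills the $r_i$. It is the Lie algebra of a unipotent group $U$ that acts on $C$.

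\begin{proposition}\label{prop U}
Assume \eqref{star}. Then $R^U=\C[r_1,\ldots,r_k]$, and the general orbit of $U$ has dimension $d-k$.
\end{proposition}

\begin{proof}
Let $\mathcal M$ be the module of rational 1-forms generated by $dR$ and the $\dlog r_i$. Then $\cH(R)$ is the module of logarithmic derivations. For $v\in N$, the derivation $\theta_v:\chi^m\mapsto\langle m,v\rangle\chi^m$ defines an element of $\cH(B)_0$. By Proposition \ref{prop descent}, it agrees on $R^U$ with a logarithmic derivation of $R$ of degree 0. Such a derivation normalizes $\fu$, so it preserves $R^U$.

Thus $R^U\subset S$ is stable under all the $\theta_v$, and is therefore spanned by monomials. These are products of the $r_i$. Since $U$ is unipotent, its field of rational invariants is $\Frac(R^U)$, and this gives the dimension of the general orbit.
\end{proof}

The next consequence will be played against Proposition \ref{prop degen}.

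\begin{corollary}\label{cor weight}
Assume \eqref{star}. Let $\zeta\in\sigma$ be a rational vector such that $R$ is graded by $\zeta$, and such that $\Theta$ and $r_2,\ldots,r_k$ have $\zeta$-weight $0$. Then the subring $R^\zeta$ of weight $0$ has dimension at least $d-1$.
\end{corollary}

\begin{proof}
Write $f^*\Theta=J\omega$ as before, so that $J\in S^\zeta$. Let $\partial$ be a logarithmic derivation that is homogeneous for $\zeta$. We apply Lemma \ref{lem lc} to the contraction of $\Theta$ with $\partial$. It shows that the extension of $\partial$ to $\Frac S$ is
\begin{equation}\label{eq diag}
\partial=\sum_{l=1}^d\frac{c_l}{J}\,\theta_{e_l},
\end{equation}
where the $e_l$ form a basis of $N$ and the $c_l\in S$ have the same $\zeta$-weight as $\partial$. In particular, this weight is non-negative.

Condition \eqref{star} does not depend on the grading, so we may replace $\xi$ by $\xi+b\zeta$. The $\xi$-degrees of derivations are bounded below. So for $b\gg0$ all the elements of $\fu$ have $\zeta$-weight 0. By Proposition \ref{prop U}, there are $\partial_1,\ldots,\partial_{d-k}\in\fu$ that are linearly independent over $R$.

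We claim that their restrictions to $R^\zeta$ are independent over $R^\zeta$. Suppose that $\partial=\sum g_i\partial_i$, with $g_i\in R^\zeta$, kills $R^\zeta$. Since it kills the $g_i$, we have $\partial^n=\sum g_{i_1}\cdots g_{i_n}\partial_{i_1}\cdots\partial_{i_n}$. So $\partial$ is locally nilpotent on $R$. It also kills $\Frac S^\zeta$, which is algebraic over $\Frac R^\zeta$. By \eqref{eq diag}, the monomials are eigenvectors of $\partial$ with eigenvalues in $\Frac S^\zeta$. Thus $\partial$ is diagonalizable on $S\otimes_{S^\zeta}\Frac S^\zeta$. Hence $\partial=0$ on $R$, which proves the claim.

We have found $d-k$ independent derivations of $R^\zeta$ that kill the algebraically independent elements $r_2,\ldots,r_k$. Therefore $\dim R^\zeta\geq d-1$.
\end{proof}

\section{Proof of Theorem \ref{affine}}\label{sec proof}

We must show that every cone with a toric cover is virtually toric. The last assertion of the theorem then follows, since a factorial toric cone is an affine space.

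Assume that there is a counterexample, and let $\delta$ be the smallest degree of a toric cover of a counterexample. By Lemma \ref{lem covers}, there is a factorial, simply connected counterexample with a toric cover of degree $\delta$. Among these, we choose $C=\Spec R$ of smallest dimension $d$; clearly $d\geq2$. Subject to this, we choose $C$ and its cover so that the number $k\leq d$ of monomial divisors is as large as possible.

\subsection{Covers branched along monomial divisors}
The following lemma only uses the minimality of $\delta$.

\begin{lemma}\label{lem star}
Every toric cover of degree $\delta$ of a factorial, simply connected counterexample $C$ satisfies \eqref{star}.
\end{lemma}

\begin{proof}
Suppose that the image of $N$ in $\pi=\pi_1(C_\reg\smallsetminus\Gamma)$ has index $\iota>1$. This index is finite. Let $n$ be larger than the order of every torsion element of $\mathrm{GL}_\rho(\Z)$. The winding numbers of the $r_i$ give a homomorphism $\pi\to(\Z/n\Z)^k$. Choose a normal subgroup of finite index in $\pi$ that lies in its kernel and in the image of $N$. By Lemma \ref{lem covers}, the corresponding cover of $C$ has a toric cover of degree $\delta/\iota<\delta$. Its universal quasi-\'etale cover $A$ is therefore toric.

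The map $A\to C$ is Galois. Its group $G$ preserves the grading, and it is generated by the inertia groups of the prime divisors $\Delta\subset A$ over $\Gamma$, because $C$ is simply connected. These groups are cyclic of order at least $n$. The group $\Cl(A)$ is free of rank at most $\rho$. Let $\T$ be the dual torus and let $V$ be the spectrum of the Cox ring of $A$, which is an affine space. The preimage $\widehat\Delta\subset V$ of $\Delta$ is a prime divisor, on which $\T$ acts generically freely.

Suppose that $g\in G$ is non-trivial, fixes $\Delta$ pointwise and acts trivially on $\Cl(A)$. Then $g$ lifts to an automorphism $\hat g$ of $V$ that commutes with $\T$, and some power of $\hat g$ lies in $\T$. On a dense open subset of $\widehat\Delta$ we have $\hat g(p)=\tau(p)p$, with $\tau(p)\in\T$. A power of $\tau$ is constant, so $\tau$ is constant. We may thus choose $\hat g$ so that it fixes $\widehat\Delta$ pointwise, and then it has finite order. It preserves the grading of $V$, since its commutator with $\mathbb{G}_m$ is a homomorphism $\mathbb{G}_m\to\T$ of finite order. So $\hat g$ is a pseudoreflection of $V$.

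By the choice of $n$, such a $g$ exists for every $\Delta$. Hence $\widehat\Delta$ is smooth, and its equation belongs to a system of homogeneous variables of $V$. Rescaling this variable gives a $\mathbb{G}_m$-action on $A$ that fixes $\Delta$ pointwise.

Consider now the linear algebraic group of all graded automorphisms of $A$ that fix $\Delta$ pointwise. It acts by a character on the conormal line at the generic point of $\Delta$. The above $\mathbb{G}_m$ surjects onto $\C^*$ under this character. The kernel of the character has no non-trivial element of finite order, so it is connected. The whole group is thus connected, and it acts trivially on $\Cl(A)$.

It follows that \emph{all} the inertia elements lift to pseudoreflections of $V$. These finitely many lifts have finite order and lie in a central extension of $G$ by $\T$. So they generate a finite group $\widehat G$, which surjects onto $G$. By the Chevalley--Shephard--Todd theorem, in the form of \cite{Ser}, the quotient $V/\widehat G$ is smooth at its vertex. It is therefore an affine space with a linear action of $\T$. Then $C=(V/\widehat G)/\!\!/\T$ is toric, a contradiction.
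\end{proof}

\subsection{The three cases}
We now distinguish cases according to the monomial divisors of $C$.

\medskip
\noindent\emph{Case 1: $k=0$.} By Lemma \ref{lem star} and Proposition \ref{prop U}, the group $U$ has a dense orbit in $C$. Orbits of unipotent groups in affine varieties are closed. So $C$ is a single orbit, hence an affine space, and it is not a counterexample.

\medskip
\noindent\emph{Case 2: $k\geq1$ and $\Gamma_1$ is regular in codimension one.} By Lemma \ref{lem split} we have $C\cong\Gamma_1\times\mathbb{A}^1$. Thus $\Gamma_1$ is a factorial, simply connected cone of dimension $d-1$, and it has a toric cover of degree at most $\delta$. By the choice of $\delta$ and $d$ it is toric. Then so is $C$, a contradiction.

\medskip
\noindent\emph{Case 3: $k\geq1$ and $\Gamma_1$ is singular in codimension one.} Let $C'$ be the cone given by Proposition \ref{prop degen}. It is isomorphic to $C$, so it is again a factorial, simply connected counterexample of dimension $d$. Its toric cover must then have degree exactly $\delta$, and it satisfies \eqref{star} by Lemma \ref{lem star}.

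The prime factors of the square-free monomial $\bar r_1\cdots\bar r_k$ define at least $k$ distinct monomial divisors of $C'$. By the maximality of $k$, each $\bar r_i$ is prime and there are no other monomial divisors. Corollary \ref{cor weight} then shows that the subring of $R'$ of $\zeta$-weight 0 has dimension at least $d-1$. By Proposition \ref{prop degen} it has dimension at most $d-2$.

\medskip
All three cases are impossible. This proves Theorem \ref{affine}, and with it Theorem \ref{main}.\qed

\end{document}
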